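\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Db}{\mathbb D}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\aL}{\mathfrak a}
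\newcommand{\gL}{\mathfrak g}
\newcommand{\hL}{\mathfrak h}
\newcommand{\lL}{\mathfrak l}
\newcommand{\nL}{\mathfrak n}
\newcommand{\pL}{\mathfrak p}
\newcommand{\rL}{\mathfrak r}
\newcommand{\sL}{\mathfrak s}

\begin{document}

\title{The critical exponent and symmetry of a bounded convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A discrete group of automorphisms of a bounded convex domain in $\Cb^d$ has critical exponent at most $2d$ for the Kobayashi distance. We prove a sharp gap theorem: if the exponent is greater than $2d-1$, then the domain is biholomorphic to a bounded symmetric domain, and for every $d\ge2$ the value $2d-1$ is attained on a non-symmetric domain. No boundary regularity is assumed, and the group need not be finitely generated or have finite covolume. This extends the rigidity theorems of Frankel for compact quotients and of Kuai, Liu and Wu for finite volume quotients.
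\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\Cb^d$ be a bounded convex domain, let $\Aut(\Omega)$ be its group of biholomorphisms, and let $K_\Omega$ be its Kobayashi distance, normalized by $K_{\Db}(0,t)=\operatorname{artanh}t$ on the unit disk. The \emph{critical exponent} of a discrete group $\Gamma\le\Aut(\Omega)$ is
\[
\delta(\Gamma)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma:K_\Omega(o,\gamma o)\le R\}.
\]
It does not depend on $o\in\Omega$. We will see that $\delta(\Gamma)\le2d$, with equality when $\Gamma$ has finite covolume. We call $\Omega$ \emph{symmetric} if it is biholomorphic to a bounded symmetric domain.

Every symmetric domain has a cocompact lattice, and hence a group of exponent $2d$. Non-symmetric domains can also carry large discrete groups. For instance, lattices in ${\rm SU}(d-1,1)$ act on
\[
\{z\in\Cb^d:|z_1|^2+\dots+|z_{d-1}|^2+|z_d|^4<1\}
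\]
with exponent $2d-2$. In this paper we determine exactly how large the exponent can be on a non-symmetric domain.

\begin{theorem}\label{thm:main}
Suppose $\Omega\subset\Cb^d$ is a bounded convex domain and $\Gamma\le\Aut(\Omega)$ is discrete. Then either
\begin{enumerate}
\item $\Omega$ is symmetric, or
\item there is $C>0$ such that $\#\{\gamma\in\Gamma:K_\Omega(o,\gamma o)\le R\}\le Ce^{(2d-1)R}$ for all $R\ge0$, and so $\delta(\Gamma)\le2d-1$.
\end{enumerate}
Moreover, if $\Aut(\Omega)$ itself is discrete, then $\delta(\Gamma)\le2d-2$.
\end{theorem}

The bound $2d-1$ cannot be lowered in any dimension $d\ge2$.

\begin{theorem}\label{thm:sharp}
For $d\ge2$ the domain
\[
\Omega_d=\left\{(z,W)\in\Bb_{d-1}\times\Cb:\big(2-\log(1-|z|^2)\big)|W|^2<\Imag W\right\}
\]
is bounded, convex and not symmetric, and $\Aut(\Omega_d)$ has a discrete subgroup with critical exponent $2d-1$.
\end{theorem}

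\begin{corollary}\label{cor:equiv}
For a bounded convex domain $\Omega\subset\Cb^d$ the following are equivalent:
\begin{enumerate}
\item $\Omega$ is symmetric;
\item some discrete subgroup of $\Aut(\Omega)$ has finite covolume;
\item some discrete subgroup of $\Aut(\Omega)$ has critical exponent greater than $2d-1$.
\end{enumerate}
\end{corollary}

\begin{remark}\
\begin{enumerate}
\item Covolume may be measured with the Bergman, K\"ahler--Einstein or Kobayashi--Eisenman volume. On convex domains these are all comparable to the measure $\Vol$ defined below~\cite{F1991,KZ2016,Y2009}.
\item The implication (2)$\Rightarrow$(1) is the theorem of Kuai, Liu and Wu~\cite{KLW}. We do not use it, and the new assertion is (3)$\Rightarrow$(1).
\item We do not treat unbounded convex domains, and we make no claim that the bound $2d-2$ for discrete $\Aut(\Omega)$ is optimal.
\end{enumerate}
\end{remark}

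\subsection{Prior Work and Motivation}

Frankel~\cite{F1989} confirmed a conjecture of Yau by showing that a Kobayashi hyperbolic convex domain with a compact quotient is symmetric. The finite volume version was open for more than thirty years. After partial results under boundary hypotheses, such as~\cite{Z2021}, it was recently settled.

\begin{theorem}[Kuai--Liu--Wu \cite{KLW}]
A bounded convex domain with a quotient of finite K\"ahler--Einstein volume is symmetric.
\end{theorem}

Finiteness of volume is used throughout~\cite{KLW}. It gives a lattice in the identity component of $\Aut(\Omega)$, a Liouville theorem on the quotient, and finite $L^2$-Betti numbers. This leaves open the problem of how much growth is needed to force symmetry when the covolume is infinite. Theorems~\ref{thm:main} and~\ref{thm:sharp} solve that problem.

We know of two earlier gap theorems of a related kind. Corlette~\cite{C1990} showed that a discrete isometry group of a quaternionic or Cayley hyperbolic space is a lattice if its exponent is close to maximal. There the space is fixed and the conclusion concerns the group, while here the conclusion concerns the space. For convex domains with $C^{1,\epsilon}$ boundary whose limit set meets two closed complex faces, Zimmer~\cite{Z2017} showed that the limit set has codimension at least two in the boundary unless the domain is biholomorphic to the ball. His proof combines Frankel's rescaling with the structure theory of Lie groups, as ours does, but it also relies on visibility properties of the Kobayashi distance which fail for general convex domains. For volume growth in the real analogue, Hilbert geometry, see~\cite{T2017,VW}.

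\subsection{Structure of the paper}

Section~\ref{sec:kob} contains preliminaries. Sections~\ref{sec:mean} to~\ref{sec:proof} prove Theorem~\ref{thm:main}, and Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp} and Corollary~\ref{cor:equiv}. The facts we use about Hermitian Lie groups are listed in an appendix.

\subsection{Outline of the Proof of Theorem~\ref{thm:main}}

The proof has three parts.

We first prove a mean value inequality for positive pluriharmonic functions over Kobayashi balls. It shows that a ball of radius $R$ has volume $O(e^{2dR})$. It also shows that a holomorphic map to the half-plane has modulus at least $e^R$ on a part of volume only $O(e^{(2d-1)R})$. This is where the number $2d-1$ comes from.

Next we give a quantitative form of Frankel's rescaling method. An integral bound for the Hessian of a convex barrier shows that orbits grow with exponent at most $2d-2$, unless some flow of automorphisms is a translation in a convex model of $\Omega$.

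Finally we locate these translations in the Lie algebra of $\Aut(\Omega)$. If some of them span an invariant Abelian ideal, we build a map to the half-plane which is equivariant for that ideal. We then push orbit points, without changing volume, into the set where this map is large. If not, there is a simple ideal of Hermitian type. Either the same pushing argument applies to the center of its maximal compact subalgebra, or the orbits are too small for dimension reasons, or $\Omega$ splits off a symmetric factor and we induct. The last step follows the comparison with $D\times\Fix(L)$, where $L$ is maximal compact, that is used for lattices in~\cite{F1989,KLW}.

\subsection{Some notations}

We write $\Hb$ for the upper half-plane, $k_\Omega$ for the infinitesimal Kobayashi metric, and $B(z,R)$ for Kobayashi balls. The measure $\Vol$ has Lebesgue density $1/|\{v:k_\Omega(z;v)<1\}|$, and it is invariant under automorphisms.

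We put $G=\Aut(\Omega)$. This is a Lie group acting properly on $\Omega$, and its Lie algebra $\gL$ consists of the complete holomorphic vector fields. We write $e^{tX}$ for the flow of $X$, and $k_\Omega(z;X)$ for the length of $X(z)$. Thus $k_\Omega(gz;X)=k_\Omega(z;\Ad(g^{-1})X)$. We fix $o\in\Omega$ and use the norm $\|X\|=\sup_{B(o,1)}k_\Omega(\cdot\,;X)$ on $\gL$. Constants, including those implicit in $\lesssim$ and $\asymp$, never depend on the radius $R$.

\section{The Kobayashi metric on convex domains}\label{sec:kob}

Throughout, $\Omega\subset\Cb^d$ is a bounded convex domain. The metric space $(\Omega,K_\Omega)$ is proper, and each $k_\Omega(z;\cdot)$ is a norm. By Lempert's theorem (\cite{L1981}, see~\cite[Chapter 2.6]{A1989}), any two points lie on a \emph{complex geodesic}, that is, a holomorphic map $\Db\to\Omega$ with a holomorphic left inverse $\Omega\to\Db$. We also use the estimate~\cite{G1990}
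\begin{equation}\label{eq:graham}
\tfrac12\le k_\Omega(z;v)\cdot\sup\{t:z+t\Db v\subset\Omega\}\le1\qquad(v\ne0).
\end{equation}

\begin{lemma}\label{lem:harnack}
Suppose $U\subset\Cb^d$ is a convex domain, $x,z\in U$, and $t=e^{-2K_U(x,z)}$. Then
\[
z+t(U-x)\subset U,\qquad k_U(z;v)\le t^{-1}k_U(x;v),\qquad k_U(x;z-x)\le t^{-1}.
\]
\end{lemma}

\begin{proof}
The domain $U$ is an intersection of half-spaces $\{\Real\ell>0\}$ with $\ell$ complex affine and $\ell(x)=1$. By the Schwarz lemma, $\ell(z)$ lies in the closed disk with diameter $[t,t^{-1}]$. So $\Real\ell(z+t(y-x))\ge t\Real\ell(y)>0$ for $y\in U$. This proves the inclusion, which implies the first inequality. The second holds because $\Real\ell(x+\zeta(z-x))>0$ for $|\zeta|<t$.
\end{proof}

A \emph{retract} is the image of an idempotent holomorphic self-map of $\Omega$. It is a closed connected complex submanifold.

\begin{lemma}\label{lem:fix}
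If $N\le G$ is compact, then $\Fix(N)$ is a non-empty retract.
\end{lemma}

\begin{proof}
There is a fixed point $x$ by~\cite[Theorem 12.2]{F1989}. Let $a:\Omega\to\Omega$ be the Haar average of the maps in $N$. By Vigu\'e's theorem~\cite{V1985}, $\Fix(a)$ is a retract, and it contains $\Fix(N)$. Vectors tangent to $\Fix(a)$ at $x$ are fixed by $Da(x)$, hence by $N$. By Cartan's linearization theorem they are tangent to $\Fix(N)$. So the two sets agree near $x$, and they are equal because $\Fix(a)$ is connected.
\end{proof}

\subsection{A potential}

We use the universal barrier of Nesterov and Nemirovskii~\cite{NN1994}:
\[
\varphi(z)=\log|\Omega_z^\circ|,\qquad\Omega_z^\circ=\{\xi\in(\Rb^{2d})^*:\xi(y-z)\le1\text{ for all }y\in\Omega\}.
\]
Let $A_z$ be the real Hessian of $\varphi$ at $z$, viewed as a quadratic form. Then $h_z(u)=A_z(u)+A_z(iu)$ is four times the Levi form. Put $r(z;u)=\sup\{t:z\pm tu\in\Omega\}$.

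\begin{lemma}\label{lem:barrier}
The function $\varphi$ is smooth and convex. With constants depending only on $d$,
\[
|d\varphi_z(u)|\lesssim r(z;u)^{-1},\qquad A_z(u)\asymp r(z;u)^{-2},\qquad h_z(u)\asymp k_\Omega(z;u)^2.
\]
Further, $|\varphi(z)-\varphi(x)|\le4dK_\Omega(x,z)$.
\end{lemma}

\begin{proof}
Let $n=2d$. The substitution $\xi\mapsto\xi/(1-\xi(u))$ gives $|\Omega^\circ_{z+u}|=\int_{\Omega^\circ_z}(1-\xi(u))^{-n-1}d\xi$. So if $\mathbb E$ denotes the average over $\Omega_z^\circ$, then
\[
d\varphi_z(u)=(n+1)\mathbb E\,\xi(u),\qquad A_z(u)=(n+1)(n+2)\mathbb E\,\xi(u)^2-(n+1)^2(\mathbb E\,\xi(u))^2.
\]
Hence $A_z(u)\asymp\mathbb E\,\xi(u)^2$. The maximum of $|\xi(u)|$ on $\Omega_z^\circ$ is $1/r(z;u)$, and by convexity $|\xi(u)|$ is at least half the maximum on a proportion $4^{-n}$ of $\Omega_z^\circ$. This gives the first two estimates, and the third follows from~\eqref{eq:graham}. Finally, Lemma~\ref{lem:harnack} gives $\Omega_z^\circ\subset e^{2K_\Omega(x,z)}\Omega_x^\circ$.
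\end{proof}

In particular $(dd^c\varphi)^d\asymp\Vol$. Fix $s>0$ and choose affine coordinates centered at $z$ in which $h_z$ is Euclidean. By Lemmas~\ref{lem:harnack} and~\ref{lem:barrier}, $B(z,s)$ lies between two Euclidean balls, and on it $h$ is comparable to the Euclidean form, with constants depending only on $d$ and $s$. We call this \emph{bounded geometry}. It implies that $\Vol B(z,s)\asymp1$ uniformly in $z$. By Lelong's inequality it also gives
\begin{equation}\label{eq:lelong}
\int_{M\cap B(z,1)}(dd^c\varphi)^m\gtrsim1
\end{equation}
for every closed complex submanifold $M\ni z$ of dimension $m$.

\section{A mean value inequality}\label{sec:mean}

\begin{proposition}\label{prop:mean}
Suppose $M\subset\Omega$ is a retract of dimension $m\ge1$, $x\in M$, and $P\ge0$ is pluriharmonic on $\Omega$. Then for all $R\ge0$,
\[
\int_{M\cap B(x,R)}P\,(dd^c\varphi)^m\le Ce^{2mR}P(x),
\]
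where $C$ depends only on $d$.
\end{proposition}

\begin{proof}
Let $\rho=\tanh K_\Omega(x,\cdot)$. By Lempert's theorem $\log\rho$ is plurisubharmonic, and $\rho(z)\asymp|z-x|$ near $x$. Put $s=\tanh(R+1)$, $U=M\cap\{\rho<s\}$ and $g=\log(\rho/s)$. Fix $\lambda>0$. Let $v$ be the supremum of the plurisubharmonic functions $u$ on $U$ such that $u\le\lambda g+O(1)$ near $x$ and $\limsup u\le\varphi$ at $\partial U$. Then $v\ge\varphi+\lambda g$.

Let $z\in U\setminus\{x\}$ and $t=\rho(z)$. Composing a complex geodesic with the retraction, we get a complex geodesic $f:\Db\to M$ with $f(0)=x$ and $f(t)=z$. It satisfies $\rho(f(\zeta))=|\zeta|$. For $u$ as above, $u\circ f-\lambda\log|\zeta/s|$ is subharmonic on $s\Db$. Its boundary values are at most $\varphi(z)+4dK_{\Db}(t,\zeta)$. Therefore
\[
v(z)\le\varphi(z)+\lambda g(z)+4d\,I(t),
\]
where $I(t)$ is the Poisson integral, in the disk $s\Db$ and at the point $t$, of $K_{\Db}(t,\cdot)$. Clearly $I(t)\to0$ as $t\to s$. For $|\zeta|=s$ we have
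\[
e^{2K_{\Db}(t,\zeta)}\le\frac{4|1-t\zeta|^2}{(1-t^2)(1-s^2)}.
\]
Since $\log|1-t\zeta|$ is harmonic, $2I(t)\le\log4X$, where $X=(1-t^2)/(1-s^2)$.

It follows that the upper regularization of $v$ belongs to the defining family, so $v$ is plurisubharmonic. Moreover $v-\varphi\to0$ at $\partial U$, and $v=\lambda g+O(1)$. By balayage $(dd^cv)^m=0$ away from $x$~\cite{BT1982}. By the comparison theorem for Lelong numbers~\cite[Chapter III, \S7]{D}, $(dd^cv)^m$ is the Dirac mass at $x$ multiplied by $c_m\lambda^m$, with $c_m$ depending only on $m$.

If $t\le\tanh R$, then $X\ge\cosh^21>2$, and $-g(z)\ge(s^2-t^2)/2\ge(1-s^2)X/4$. Take $\lambda=C_1\cosh^2(R+1)$ with $C_1=C_1(d)$ large. Then on $M\cap B(x,R)$,
\[
v-\varphi\le-C_1X/4+2d\log4X\le-2.
\]
So $w=\max(v,\varphi-1)$ equals $\varphi-1$ on $M\cap B(x,R)$, and equals $v$ near $\partial U$. Now
\[
(dd^cw)^m-(dd^cv)^m=dd^c\Big((w-v)\sum_{j=0}^{m-1}(dd^cw)^j\wedge(dd^cv)^{m-1-j}\Big).
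\]
These currents are defined because $v$ has an isolated singularity~\cite[Chapter III, \S4]{D}. The current in parentheses has compact support and $dd^cP=0$. Hence $\int_UP(dd^cw)^m=c_m\lambda^mP(x)$, which proves the proposition.
\end{proof}

For $E\subset\Omega$, let $\Nc(E,R)$ be the least number of unit Kobayashi balls needed to cover $E\cap B(o,R)$.

\begin{corollary}\label{cor:mean}\
\begin{enumerate}
\item If $M$ is a retract of dimension $m$, then $\Nc(M,R)\lesssim e^{2mR}$.
\item If $F:\Omega\to\Hb$ is holomorphic and $C_0\ge0$, then
\[
\Vol\{z\in B(o,R+C_0):|F(z)|\ge e^R\}\lesssim e^{(2d-1)R}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $P=1$ and use~\eqref{eq:lelong} and bounded geometry. For (2), let $T=e^R$, and let $P(z)$ be the harmonic measure of $\Rb\setminus[-T,T]$ in $\Hb$ seen from $F(z)$. Then $P\ge1/2$ where $|F|\ge T$, while $P(o)\lesssim1/T$.
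\end{proof}

\section{Constructing translations}\label{sec:trans}

A \emph{convex model} of $\Omega$ is an injective holomorphic map $\Phi:\Omega\to\Cb^d$ with convex image. To each convex model we attach the map
\[
V^\Phi(x,z)=D\Phi(x)^{-1}(\Phi(z)-\Phi(x))\in T_x\Omega.
\]
By Lemma~\ref{lem:harnack},
\begin{equation}\label{eq:V}
k_\Omega(x;V^\Phi(x,z))\le e^{2K_\Omega(x,z)}.
\end{equation}
The following compactness statement is due to Frankel~\cite{F1989}.

\begin{lemma}\label{lem:frankel}
Suppose $x_j\to x$ in $\Omega$, and $\Phi_j$ are convex models with $\Phi_j(x_j)=0$ and $D\Phi_j(x_j)=I$. After passing to a subsequence, $\Phi_j$ converges to a convex model $\Phi$. Each compact subset of $\Phi(\Omega)$ lies in $\Phi_j(\Omega)$ for large $j$. If $w_j\in\Phi_j(\Omega)$ and $w_j\to w$, then $sw\in\Phi(\Omega)$ for $0\le s<1$.
\end{lemma}

\begin{proof}
By~\eqref{eq:V} the $\Phi_j$ form a normal family. A limit $\Phi$ has $D\Phi(x)=I$, so Hurwitz's theorem gives injectivity and the claim about compact sets. In particular the sets $\Phi_j(\Omega)$ eventually contain a fixed ball about $0$. By convexity they eventually contain a fixed neighborhood of $[0,sw]$. So $\Phi_j^{-1}(sw)$ stays at bounded distance from $x_j$, and $sw\in\Phi(\Omega)$. Applying this to convex combinations of points of $\Phi(\Omega)$, dilated slightly, shows that $\Phi(\Omega)$ is convex.
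\end{proof}

Let $\Wc$ be the set of $Y\in\gL$ such that the flow of $iY$ exists for all positive times. Generators of holomorphic semigroups on $\Omega$ form a closed convex cone~\cite{RS2005}. So $\Wc$ is a closed convex $\Ad(G)$-invariant cone, and $\Wc\cap-\Wc=\{0\}$ by Liouville's theorem.

For $Y\in\Wc$ the flow extends to a holomorphic family of injective self-maps $e^{\zeta Y}$ of $\Omega$, for $\Imag\zeta\ge0$. Each orbit extends to a half-plane $\Imag\zeta>-\epsilon$, where $\epsilon>0$ depends on the point. Hence, for $\Imag\zeta\ge0$,
\begin{equation}\label{eq:log}
k_\Omega(e^{\zeta Y}z;Y)\le k_\Omega(z;Y),\qquad K_\Omega(z,e^{\zeta Y}z)\le C_{z,Y}\log(2+|\zeta|).
\end{equation}

\begin{definition}
A field $Y\in\Wc$ is a \emph{translation} if $\Phi_*Y$ is a constant vector field for some convex model $\Phi$. We write $\Tc$ for the set of translations.
\end{definition}

The set $\Tc$ is an $\Ad(G)$-invariant cone, not convex in general. It is closed, by Lemma~\ref{lem:frankel} applied to models normalized at $o$. By Lemma~\ref{lem:harnack},
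\begin{equation}\label{eq:translength}
k_\Omega(z;Y)\le e^{2K_\Omega(x,z)}k_\Omega(x;Y)\qquad(Y\in\Tc).
\end{equation}

\begin{theorem}\label{thm:trans}
If $\Tc=\{0\}$, then $\Nc(G\cdot o,R)\lesssim(1+R)e^{(2d-2)R}$.
\end{theorem}

\begin{proof}
Assume $o=0$ and put $E=G\cdot B(0,1)$. It is enough to bound $\Vol(E\cap B(0,R))$. Let $1-\tau$ be the Minkowski gauge of $\Omega$, so that $\tau$ is comparable to the Euclidean distance to $\partial\Omega$. By Lemma~\ref{lem:harnack}, $\tau\ge e^{-2R}$ on $B(0,R)$.

When $\tau(z)<1/2$, let $e_z=-\tau(z)z$. Then $k_\Omega(z;e_z)\lesssim1$ and $z-2e_z\notin\Omega$, while $z+se_z\in\Omega$ for $0\le s\le1/\tau(z)$. Define
\[
q(z)=\inf\{A_z(u)+A_z(v):u+iv=e_z\}.
\]

\noindent\textbf{Claim 1:} There are $\eta,\tau_0>0$ such that $q\ge\eta$ on $E\cap\{\tau<\tau_0\}$.

\smallskip
Otherwise there are points $z_j=g_jx_j$ with $g_j\in G$, $x_j\to x\in\Omega$ and $\tau(z_j)\to0$, and decompositions $e_{z_j}=u_j+iv_j$ with $A_{z_j}(u_j)+A_{z_j}(v_j)\to0$. We have $iu_j=ie_{z_j}+v_j$ and $iv_j=e_{z_j}-u_j$. So by Lemma~\ref{lem:barrier}, $u_j$ and $v_j$ have bounded Kobayashi length at $z_j$, while $r(z_j;u_j)$ and $r(z_j;v_j)$ tend to infinity.

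Let $L_j=Dg_j(x_j)^{-1}$ and $\Phi_j=L_j(g_j-z_j)$. Pass to a subsequence along which $\Phi_j\to\Phi$ and the vectors $L_je_{z_j},L_ju_j,L_jv_j$ converge to $e,u,v$. By Lemma~\ref{lem:frankel}, $\Phi(\Omega)$ contains the lines $\Rb u$ and $\Rb v$ and the ray $\Rb_+e$, but not the point $-2e$. So $e\ne u$, that is, $v\ne0$. The open convex set $\Phi(\Omega)$ is mapped into itself by translation along $\Rb v$, and along positive multiples of $iv=e-u$. Thus $\Phi^*v$ is a non-zero element of $\Tc$, a contradiction.

\smallskip
Let $\sigma(z)$ be the elementary symmetric function of degree $d+1$ in the $2d$ Euclidean eigenvalues of $A_z$.

\smallskip
\noindent\textbf{Claim 2:} $\sigma(z)\gtrsim\tau(z)^{-2}q(z)\det_{\Cb}h_z$.

\smallskip
Write $J$ for the complex structure of $\Cb^d$, and extend $A_z$ to a Hermitian form on $\Cb^d\otimes_{\Rb}\Cb=T^{1,0}\oplus T^{0,1}$. Then $A_z(w-\sqrt{-1}Jw)=h_z(w)$. Let $\bar e=e_z+\sqrt{-1}Je_z\in T^{0,1}$. For every $w$,
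\[
A_z(\bar e+w-\sqrt{-1}Jw)=A_z(e_z+w)+A_z(J(e_z-w))\ge4q(z).
\]
So the squared $A_z$-distance from $\bar e$ to $T^{1,0}$ is at least $4q(z)$. Choose a unitary basis whose first $d$ vectors span $T^{1,0}$ and whose next vector is $\bar e/|\bar e|$. The leading principal minor of order $d+1$ is then $\gtrsim|e_z|^{-2}q(z)\det_{\Cb}h_z$. The principal minors of this order are non-negative and sum to $\sigma(z)$, so the claim follows.

\smallskip
On the convex set $\{\tau>s\}$ we have $|\nabla\varphi|\lesssim1/s$. So the map $z\mapsto z+s\nabla\varphi(z)$, which is injective because $\varphi$ is convex, sends this set into a ball independent of $s$. Its Jacobian is at least $s^{d+1}\sigma$. Hence $\int_{\{\tau>s\}}\sigma\lesssim s^{-d-1}$. Together with the two claims, this gives
\[
\Vol(E\cap\{s<\tau\le2s\})\lesssim s^{1-d}\qquad(2s<\tau_0).
\]
Summing over dyadic $s\ge e^{-2R}/2$ completes the proof.
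\end{proof}

\section{Half-plane actions}\label{sec:half}

\subsection{A distance estimate}

For flows in $\Wc$, the sum in the triangle inequality can be replaced by a maximum.

\begin{lemma}\label{lem:push}
If $Y\in\Wc$, $z\in\Omega$ and $x\in\Rb$, then
\[
K_\Omega(o,e^{xY}z)\le\max\{K_\Omega(o,z),\log(1+|x|)\}+k_\Omega(o;Y)+k_\Omega(z;Y).
\]
\end{lemma}

\begin{proof}
Let $R$ be the maximum on the right and let $t=\tanh R$. Note that $K_{\Hb}(i,x+i)\le\log(1+|x|)$. So there are holomorphic maps $f:\Db\to\Omega$ and $W:\Db\to\Hb$ with $f(0)=o$, $f(t)=z$, $W(0)=i$ and $W(t)=x+i$. The disk $\zeta\mapsto e^{W(\zeta)Y}f(\zeta)$ shows that $K_\Omega(e^{iY}o,e^{iY}e^{xY}z)\le R$. By~\eqref{eq:log}, $K_\Omega(y,e^{iY}y)\le k_\Omega(y;Y)$ for all $y$. Apply this with $y=o$ and $y=e^{xY}z$.
\end{proof}

\subsection{Averaging convex models}

\begin{lemma}\label{lem:average}
Suppose $H\le G$ is Abelian and $\Phi$ is a convex model. The closed convex hull of $\{V^{\Phi\circ a}:a\in H\}$ contains a map $V$ with
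\[
V(ax,az)=Da(x)V(x,z)\qquad(a\in H).
\]
It satisfies~\eqref{eq:V}, $V(x,x)=0$ and $D_zV(x,x)=I$.

Suppose also that $X\in\Wc$, $e^{\Rb X}\subset H$ and $x,z\in\Omega$. Then $g(\zeta)=V(x,e^{\zeta X}z)$ extends to an entire function, and there is $C$ such that for $\Imag\zeta\ge0$,
\begin{equation}\label{eq:entire}
|g(\zeta)|+k_\Omega\big(e^{\zeta X}x;De^{\zeta X}(x)g(-\zeta)\big)\le(2+|\zeta|)^C.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:V} the hull is compact in the space of holomorphic maps $\Omega\times\Omega\to\Cb^d$. The formula $(a^*V)(x,z)=Da(x)^{-1}V(ax,az)$ defines a linear action, and $a^*V^\Psi=V^{\Psi\circ a}$. The Markov--Kakutani theorem provides a fixed point.

For real $\zeta$, invariance gives $g(-\zeta)=De^{\zeta X}(x)^{-1}V(e^{\zeta X}x,z)$. The right side is holomorphic near $\Imag\zeta\ge0$, so $g$ is entire. The bound follows from~\eqref{eq:V} and~\eqref{eq:log}.
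\end{proof}

\subsection{Maps to the half-plane}

\begin{proposition}\label{prop:abel}
Suppose $\aL\subset\gL$ is a non-zero Abelian subalgebra spanned by $\Tc\cap\aL$. Then there are a holomorphic map $F:\Omega\to\Hb$ and a linear map $\psi:\aL\to\Rb$ such that
\[
F(e^Xz)=F(z)+\psi(X)\qquad(X\in\aL),
\]
and $\psi>0$ on $(\Tc\cap\aL)\setminus\{0\}$.
\end{proposition}

\begin{proof}
Fix a non-zero $Y\in\Tc\cap\aL$ and a convex model $\Phi$ in which it is constant. Let $H=e^{\aL}$, and let $b(z)>0$ be the maximal existence time of the flow of $-iY$ from $z$. It is finite by Liouville's theorem. It is $H$-invariant, and $b(e^{\zeta Y}z)=b(z)+\Imag\zeta$. For every $a\in H$ the field $Y$ is constant in the model $\Phi\circ a$, so $b$ is concave in that model.

Choose a point $x$ where $b$ is differentiable, and write $db_x=\Imag\theta$ with $\theta$ complex linear. Then $\theta(Y(x))=1$. By concavity,
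\[
b(z)\le b(x)+\Imag\theta\big(V^{\Phi\circ a}(x,z)\big)\qquad(a\in H).
\]
Let $V$ be given by Lemma~\ref{lem:average} and put $F_Y(z)=ib(x)+\theta(V(x,z))$. Then $\Imag F_Y\ge b>0$. Since $D_zV^{\Phi\circ a}(x,z)Y(z)=Y(x)$, we also have $YF_Y=1$.

Now let $X\in\Tc\cap\aL$. In a model where $X$ is constant, the derivative of $e^{\zeta X}$ is the identity. So Lemma~\ref{lem:harnack} and~\eqref{eq:log} give
\[
k_\Omega(x;w)\le(2+|\zeta|)^Ck_\Omega\big(e^{\zeta X}x;De^{\zeta X}(x)w\big)\qquad(\Imag\zeta\ge0).
\]
By~\eqref{eq:entire}, the entire function $F_Y(e^{\zeta X}z)$ of $\zeta$ has polynomial growth, so it is a polynomial. It maps $\Hb$ into $\Hb$, so it equals $F_Y(z)+\beta(z)\zeta$ with $\beta(z)\ge0$. The function $\beta=XF_Y$ is holomorphic and real, hence constant.

By linearity, $XF_Y$ is a real constant $\psi_Y(X)$ for all $X\in\aL$. We have $\psi_Y\ge0$ on $\Tc\cap\aL$ and $\psi_Y(Y)=1$. The unit vectors of $\Tc\cap\aL$ form a compact set, so a finite sum of the maps $F_Y$ has the required properties.
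\end{proof}

We also need a weaker statement for elements of $\Wc$ that may not be translations.

\begin{proposition}\label{prop:boole}
If $Z\in\Wc$ has no zero in $\Omega$, then there is a holomorphic map $F:\Omega\to\Hb$ such that for all $z\in\Omega$ and $T>0$,
\[
\big|\{t\in\Rb:|F(e^{tZ}z)|\le T\}\big|\le4\pi T.
\]
\end{proposition}

\begin{proof}
Write $f_\zeta=e^{\zeta Z}$. Let $V$ be given by Lemma~\ref{lem:average} for $H=e^{\Rb Z}$ and $\Phi={\rm id}$.

\smallskip
\noindent\textbf{Claim:} There is $c>0$ such that $e^{2K_\Omega(o,f_{iT}o)}\ge cT$ for large $T$.

\smallskip
Put $\Lambda_x=D_z^2V(x,z)|_{z=x}$. Differentiating the invariance of $V$ twice shows that the holomorphic connection $\nabla_uw=Dw(u)+\Lambda_x(u,w)$ is $H$-invariant. By~\eqref{eq:graham}, \eqref{eq:V} and the Cauchy estimates,
\[
k_\Omega(x;\Lambda_x(u,w))\lesssim k_\Omega(x;u)k_\Omega(x;w).
\]
Combined with Lemma~\ref{lem:harnack}, this shows that parallel transport along a path of Kobayashi length $\ell$ distorts Kobayashi norms by a factor at most $e^{C\ell}$.

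Along the orbit $\zeta\mapsto f_\zeta o$ use the frame $Df_\zeta(o)$. In this frame the connection matrix is holomorphic, and it is constant for real $\zeta$. So it is a constant matrix $B$, and the fields $Df_\zeta(o)e^{-\zeta B}w$ are parallel. The orbit contains a path from $o$ to $f_\zeta o$ of length $O(\log(2+|\zeta|))$. Hence, for $\Imag\zeta\ge0$,
\begin{equation}\label{eq:B}
(2+|\zeta|)^{-C}|e^{\zeta B}w|\le k_\Omega(f_\zeta o;Df_\zeta(o)w)\le(2+|\zeta|)^C|e^{\zeta B}w|.
\end{equation}
The middle term is at most $k_\Omega(o;w)$, so the eigenvalues of $B$ lie in $i[0,\infty)$. Let $\Pi$ be the spectral projection onto the generalized kernel of $B$.

If $\Pi Z(o)=0$, then by~\eqref{eq:B} the speed of $T\mapsto f_{iT}o$ decays exponentially. This path then converges to a zero of $Z$ in $\Omega$, contrary to our hypothesis. So $\Pi Z(o)\ne0$.

Let $g(\zeta)=V(o,f_\zeta o)$. We have $|\Pi w|\le(2+|\zeta|)^C|e^{\zeta B}w|$, so~\eqref{eq:entire} and~\eqref{eq:B} show that $\Pi g$ is a polynomial. It is non-constant because $g'(0)=Z(o)$. Thus $|g(iT)|\gtrsim T$ for large $T$, and the claim follows from~\eqref{eq:V}.

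\smallskip
By Lempert's theorem there are holomorphic maps $F_T:\Omega\to\Hb$ with $F_T(o)=i$ and $\Imag F_T(f_{iT}o)\ge cT$. By the Schwarz lemma, $y^{-1}\Imag F_T(f_{iy}o)$ is non-increasing in $y$. So a subsequential limit $F$ satisfies $\Imag F(f_{iy}o)\ge cy$ for all $y>0$.

For each $z$, the angular derivative $a(z)=\lim_{y\to\infty}F(f_{iy}z)/(iy)$ exists and is real. The quotients are locally bounded in $z$, because $K_\Omega(f_{iy}z,f_{iy}o)\le K_\Omega(z,o)$. So $a$ is holomorphic, hence a positive constant. Rescale $F$ so that $a=1$.

We finish with Boole's argument. The function $u(\zeta)=-1/(F(f_\zeta z)+iT)$ maps $\Hb$ to $\Hb$, and $iy\,u(iy)\to-1$. By the Herglotz representation, $\int_{\Rb}\Imag u(t)\,dt\le\pi$. On the other hand, $\Imag u(t)\ge1/(4T)$ whenever $|F(f_tz)|\le T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A discrete group acting on a product may project to a non-discrete group on a factor. For the induction we therefore use a statement about all of $G$.

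\begin{definition}
We say that $\Omega$ is \emph{thin} if there are a finite index subgroup $G'\le G$ and a subset $G^+\subset G'$ such that
\[
G'=G^+\cup(G^+)^{-1}\quad\text{and}\quad\Nc(G^+\cdot o,R)\lesssim e^{(2d-1)R}.
\]
\end{definition}

By bounded geometry this does not depend on $o$. The last estimate holds as soon as $\Vol(G^+\cdot B(o,1)\cap B(o,R))\lesssim e^{(2d-1)R}$.

\begin{theorem}\label{thm:thin}
Every bounded convex domain is symmetric or thin.
\end{theorem}

This implies Theorem~\ref{thm:main}. Indeed, if $\Gamma$ is discrete, then each unit ball contains $\gamma o$ for a bounded number of $\gamma\in\Gamma$. Further, $\Gamma\cap G'$ has finite index in $\Gamma$, and $K_\Omega(o,\gamma o)=K_\Omega(o,\gamma^{-1}o)$. So a thin domain satisfies alternative (2). The last assertion of Theorem~\ref{thm:main} follows from Theorem~\ref{thm:trans}.

We prove Theorem~\ref{thm:thin} by induction on $d$. The case $d=1$ is the Riemann mapping theorem. For the rest of the section, assume that $d\ge2$ and that $\Omega$ is not thin. By Theorem~\ref{thm:trans}, $\Tc\ne\{0\}$.

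\subsection{There are no compact normal subgroups}

\begin{lemma}\label{lem:compact}
A compact subgroup $N\le G$ normalized by a finite index subgroup $G'\le G$ is trivial.
\end{lemma}

\begin{proof}
Otherwise $\Fix(N)$ is a $G'$-invariant retract of dimension at most $d-1$. Taking $o\in\Fix(N)$, Corollary~\ref{cor:mean}(1) shows that $\Omega$ is thin.
\end{proof}

\subsection{There are no invariant Abelian algebras of translations}

\begin{lemma}\label{lem:abelian}
An $\Ad(G)$-invariant Abelian subalgebra of $\gL$ contains no non-zero translation.
\end{lemma}

\begin{proof}
Otherwise the translations it contains span a non-zero invariant Abelian subalgebra $\aL$. Let $F$ and $\psi$ be as in Proposition~\ref{prop:abel}. The set $\Sigma=\{Y\in\Tc\cap\aL:\psi(Y)=1\}$ is compact, and the convex hull $\Delta$ of $\Sigma\cup\{0\}$ has non-empty interior in $\aL$. Let
\[
G^+=\{g\in G:|\det\Ad(g)|_{\aL}|\ge1\},
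\]
so that $G=G^+\cup(G^+)^{-1}$.

For each $g\in G^+$ there is $Y\in\Sigma$ with $\Ad(g^{-1})Y\in\Delta$. If not, there is $\lambda>1$ such that $\psi\circ\Ad(g^{-1})\ge\lambda\psi$ on the invariant cone $\Rb_+\Delta$. Then $\Ad(g^{-1})\Delta\supset\lambda\Delta$, which contradicts $g\in G^+$.

Let $C_0=1+\max_\Delta\|\cdot\|$, and let $Y_1,Y_2,\dots$ be dense in $\Sigma$. By the previous paragraph, $G^+\cdot B(o,1)$ is contained in the union of the sets $\{z:k_\Omega(z;Y_j)<C_0\}$. These sets are $e^{\aL}$-invariant. Replace them by disjoint invariant Borel subsets $E_j$ with the same union $E$.

Given $R$, define $\Theta:E\to E$ to be the time $2e^R$ map of $Y_j$ on $E_j$. Then $\Theta$ is a volume preserving bijection, and $F\circ\Theta=F+2e^R$. By Lemma~\ref{lem:push}, $\Theta(E\cap B(o,R))\subset B(o,R+C)$. For each $z\in E$, one of $|F(z)|$ and $|F(\Theta z)|$ is at least $e^R$. So by Corollary~\ref{cor:mean}(2),
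\[
\Vol(E\cap B(o,R))\le2\Vol\{z\in B(o,R+C):|F(z)|\ge e^R\}\lesssim e^{(2d-1)R}.
\]
Hence $\Omega$ is thin, a contradiction.
\end{proof}

\subsection{There is a simple ideal of Hermitian type}

We use the following observation. Suppose $Y\in\Tc$, and $\ad X$ is nilpotent or diagonalizable over $\Rb$. Then the leading coefficient of $e^{t\ad X}Y$ as $t\to+\infty$ lies in $\Tc$, because $\Tc$ is a closed invariant cone.

\begin{lemma}\label{lem:ideal}
The algebra $\gL$ has a non-compact simple ideal $\sL$ whose highest restricted root space contains a non-zero translation.
\end{lemma}

\begin{proof}
Let $\nL$ be the largest nilpotent ideal of $\gL$. Suppose some $Y\in\Tc$ does not commute with $\nL$. Applying the observation repeatedly with $X\in\nL$, we move down the lower central series of $\nL$ and reach a non-zero translation in the center of $\nL$. This contradicts Lemma~\ref{lem:abelian}. So the ideal $\hL$ spanned by $\Tc$ commutes with $\nL$. Then $\hL\cap\nL$ is central in $\nL$, and so $\Tc\cap\nL=\{0\}$.

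Let $\rL$ be the radical of $\hL$. It is a solvable ideal of $\gL$, so $[\rL,\rL]\subset\nL$ and $[\rL,[\rL,\rL]]=0$. Hence $\rL\subset\nL$, and $\rL$ is central in $\hL$. Since $\hL\not\subset\nL$, the algebra $[\hL,\hL]$ is semisimple and non-zero. Let $\sL$ be one of its simple ideals. It is an ideal of $\gL$, and $\gL$ is the direct sum of $\sL$ and its centralizer.

The group $G$ permutes the finitely many non-Abelian simple ideals of $\gL$. If $\sL$ were of compact type, it would generate a compact subgroup contradicting Lemma~\ref{lem:compact}. So $\sL$ is non-compact.

Some $Y\in\Tc$ has a non-zero component in $\sL$. The adjoint representation of $\sL$ is irreducible, so after conjugating we may assume that $Y$ has a non-zero component in the highest restricted root space. Now apply the observation with $X$ in the open positive Weyl chamber.
\end{proof}

Let $S\le G$ be the connected subgroup with Lie algebra $\sL$, and let $Q$ be its centralizer in $G$. Since $\sL$ has finitely many outer automorphisms, $G'=SQ$ has finite index in $G$. Let $\sL=\lL\oplus\pL$ be a Cartan decomposition, and let $L\le S$ be the connected subgroup with Lie algebra $\lL$.

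Average a non-zero element of $\Tc\cap\sL$ over the compact group $\Ad(L)|_{\sL}$. The result $Z$ lies in $\Wc$, and it is non-zero because $\Wc$ contains no line. So $\sL$ is of Hermitian type and $Z$ spans the center of $\lL$. Scale $Z$ by a positive number so that $(\ad Z)^2=-1$ on $\pL$.

We now use the notation $D$, $x_0$, $m$, $L_0$, $Y_1,\dots,Y_r$ of the appendix. By Lemma~\ref{lem:ideal} we can choose signs so that every $Y_j$ lies in $\Tc$. Each $g\in G'$ can be written as
\begin{equation}\label{eq:decomp}
g=l\,n\,w,\qquad l\in L_0,\quad n=e^{x_1Y_1+\dots+x_rY_r},\quad w\in LQ.
\end{equation}

\begin{lemma}\label{lem:decomp}
If $go\in B(o,R)$, then in~\eqref{eq:decomp} we have $\max|x_j|\lesssim e^R$ and $wo\in B(o,R+C)$. Moreover, $e^{tZ}go\in B(o,R+C)$ for $0\le t\le8\pi e^R$.
\end{lemma}

\begin{proof}
The algebra $\sL$ is spanned by translations. So~\eqref{eq:translength} gives $\|\Ad(g^{-1})|_{\sL}\|\lesssim e^{2R}$, and~\eqref{eq:norm} gives $\max|x_j|\lesssim e^R$.

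The group $\Ad(LQ)|_{\sL}$ is compact. So $Z$ and the $Y_j$ have uniformly bounded length on $LQ\cdot o$. Since the $Y_j$ commute, their lengths stay bounded along each other's flows. Starting from $nwo=l^{-1}go$ and applying Lemma~\ref{lem:push} $r$ times gives $wo\in B(o,R+C)$.

Write $t=2\pi j+t'$ with $j$ an integer and $0\le t'<2\pi$. Since $e^{2\pi Z}$ is central in $S$,
\[
e^{tZ}g=(e^{t'Z}l)\,n\,(e^{2\pi jZ}w).
\]
Apply Lemma~\ref{lem:push} once to $Z$ at $wo$, and then once to each $Y_j$. The factor $e^{t'Z}l$ lies in a fixed compact set, so the last assertion follows.
\end{proof}

\subsection{The center of $S$ is trivial}

\begin{lemma}\label{lem:center}
The field $Z$ has a zero in $\Omega$, and $S$ has trivial center.
\end{lemma}

\begin{proof}
Suppose $Z$ has no zero, and let $F$ be as in Proposition~\ref{prop:boole}. Let $E=G'\cdot B(o,1)\cap B(o,R)$. By Lemma~\ref{lem:decomp}, $e^{tZ}E\subset B(o,R+C)$ for $t\in[0,8\pi e^R]$. For each $z$ we have $|F(e^{tZ}z)|\ge e^R$ on at least half of this interval. The flow preserves volume, so Fubini's theorem and Corollary~\ref{cor:mean}(2) give
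\[
\Vol(E)\le2\Vol\{z\in B(o,R+C):|F(z)|\ge e^R\}\lesssim e^{(2d-1)R}.
\]
Thus $\Omega$ is thin, a contradiction.

So $e^{\Rb Z}$ fixes a point, and therefore $L$ is relatively compact in $G$. The center of $S$ lies in $L$ and is normal in $G'$. Its closure is trivial by Lemma~\ref{lem:compact}.
\end{proof}

Thus $\Ad$ identifies $S$ with a closed linear group. In particular $S$ is closed in $G$, $L$ is a maximal compact subgroup of $S$, and $G'=S\times Q$.

\subsection{The domain is a product}

Let $M=\Fix(L)$. It is a $Q$-invariant retract, of some dimension $m'$. Take $o\in M$ and define
\[
\Psi:D\times M\to\Omega,\qquad\Psi(sx_0,u)=su.
\]

\begin{lemma}\label{lem:product}
The map $\Psi$ is a biholomorphism.
\end{lemma}

\begin{proof}
The stabilizer in $S$ of a point $u\in M$ is compact and contains $L$, so it equals $L$. Since $L$ is its own normalizer in $S$, the map $\Psi$ is injective.

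Let $B=DZ(u)$. The maps $e^{\zeta Z}$ with $\Imag\zeta\ge0$ fix $u$ and preserve $\Omega$. So $B$ is diagonalizable with eigenvalues in $i[0,\infty)$. The injective map $\pL\to T_u\Omega$, $X\mapsto X(u)$, intertwines $\ad Z$ with $B$. Therefore $B^2=-1$ on its image, and so $B=i$ there. Also $B=0$ on $T_uM$. Hence $D\Psi$ is complex linear and injective at $(x_0,u)$, and by $S$-equivariance everywhere. So $\Psi$ is a holomorphic immersion and $m+m'\le d$.

Suppose $g=sv\in S\times Q$ and $go\in B(o,R)$. By Lemma~\ref{lem:decomp} and~\eqref{eq:norm}, $K_D(x_0,sx_0)\le R+C$ and $vo\in M\cap B(o,R+C)$. For another element $s'v'$ we have
\[
K_\Omega(svo,s'v'o)\le K_\Omega(so,s'o)+K_\Omega(vo,v'o)\le K_D(sx_0,s'x_0)+K_\Omega(vo,v'o).
\]
Corollary~\ref{cor:mean}(1), applied to the convex domain $D$ and to the retract $M$, now gives $\Nc(G'\cdot o,R)\lesssim e^{2(m+m')R}$. Since $\Omega$ is not thin, $m+m'=d$. So $\Psi$ has open image.

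The flow of $Z$ acts on $D$ by $x\mapsto e^{it}x$. By analytic continuation, $e^{iTZ}\Psi(x,u)=\Psi(e^{-T}x,u)$, which tends to $u$ as $T\to\infty$. Since $e^{iTZ}$ fixes $o$, we get $K_\Omega(o,u)\le K_\Omega(o,\Psi(x,u))$. As $S$ acts properly, $\Psi$ is proper, and therefore onto.
\end{proof}

The next fact goes back to Frankel~\cite[Corollary 5.5]{F1989}.

\begin{lemma}
$M$ is a bounded convex domain in a complex affine subspace of $\Cb^d$.
\end{lemma}

\begin{proof}
Let $\pi:\Omega\to D$ be the projection, so that $M=\pi^{-1}(x_0)$. Fix $u\in M$ and $t\in[0,1]$. For $u'\in M$ put
\[
f_{u'}(x)=\pi\big(t\Psi(x,u)+(1-t)\Psi(x,u')\big).
\]
This is a holomorphic family of self-maps of $D$ with $f_u={\rm id}$. Suppose that the expansion of $f_{u'}-{\rm id}$ at $u'=u$ had a first non-zero homogeneous term. In the $j$-th iterate this term is multiplied by $j$, which contradicts the Cauchy estimates. So $f_{u'}={\rm id}$ for all $u'$. Taking $x=x_0$ shows that $M$ is convex. A convex complex submanifold is open in its affine hull, and this hull is complex.
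\end{proof}

We can now finish the induction. Suppose $M$ is neither a point nor symmetric. Since $m'<d$, it is thin. Let $G_M'$ and $G_M^+$ be as in the definition, and let $Q'$ and $Q^+$ be their preimages under $Q\to\Aut(M)$. The Kobayashi distance of $D\times M$ is the maximum of the distances on the factors. Hence
\[
\Nc((S\times Q^+)\cdot o,R)\lesssim e^{2mR}e^{(2m'-1)R}=e^{(2d-1)R}.
\]
Since $S\times Q'$ has finite index in $G$, the domain $\Omega$ is thin, a contradiction. So $M$ is a point or is symmetric, and $\Omega\cong D\times M$ is symmetric. This proves Theorem~\ref{thm:thin}, and with it Theorem~\ref{thm:main}. \qed

\section{Proofs of Theorem~\ref{thm:sharp} and Corollary~\ref{cor:equiv}}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\eta(z)=2-\log(1-|z|^2)$. The function $s\mapsto1/(2-\log s)$ is increasing and concave on $(0,1]$, so $1/\eta$ is concave on $\Bb_{d-1}$. Also $|W|^2/\Imag W$ is convex on $\Hb$. So $\Omega_d$ is convex, and it is bounded because $|W|<1/2$ on it. The substitution $w=-1/W$ identifies $\Omega_d$ with
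\[
U=\{(z,w)\in\Bb_{d-1}\times\Cb:\Imag w>\eta(z)\}.
\]

For $g\in\Aut(\Bb_{d-1})$ the complex Jacobian $J_g$ satisfies $\eta(gz)=\eta(z)-\frac2d\log|J_g(z)|$. So each branch of $\log J_g$ gives a lift
\[
(z,w)\mapsto\Big(gz,\;w-\tfrac{2i}{d}\log J_g(z)\Big)
\]
in $\Aut(U)$. These lifts form a covering group of $\Aut(\Bb_{d-1})$. Following the loop $z\mapsto e^{i\theta}z$ shows that its identity component contains a non-trivial real translation in $w$. So this component is a connected simple Lie group with infinite center, and hence is not linear. The identity component of the automorphism group of a symmetric domain is linear. Thus $U$ is not symmetric.

Let $\Gamma_0\le\Aut(\Bb_{d-1})$ be a cocompact lattice, and let $\Gamma$ be the group of all lifts of its elements. Then $\Gamma$ is discrete. Take $o=(0,3i)$. The lifts of $g\in\Gamma_0$ send $o$ to points $(g0,w)$ with $\Imag w=\eta(g0)+1$, and $\Real w$ runs through a progression of step $4\pi/d$. So for large $R$ there are $\gtrsim e^{(2d-2)R}e^R$ elements of $\Gamma$ with
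\[
K_{\Bb_{d-1}}(0,g0)\le R\quad\text{and}\quad|\Real w|\le e^R.
\]

Let $T=2R+5$. The domain $U$ contains the product $\tanh(R+1)\Bb_{d-1}\times\{\Imag w>T\}$. In this product, the points $(0,i(T+1))$ and $(g0,\Real w+i(T+1))$ are at distance at most $R+C$. Moving in the half-plane fibers of $U$, they are within $O(\log R)$ of $o$ and of $(g0,w)$ respectively. Hence $K_U(o,(g0,w))\le R+O(\log R)$, and $\delta(\Gamma)\ge2d-1$. Theorem~\ref{thm:main} gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
The implication (1)$\Rightarrow$(2) is Borel's theorem~\cite{B1963}, and (3)$\Rightarrow$(1) is Theorem~\ref{thm:main}. Corollary~\ref{cor:mean}(1) gives $\delta(\Gamma)\le2d$ for every discrete $\Gamma$. It remains to show that equality holds when $\Gamma$ has finite covolume.

We first claim that, uniformly in $x\in\Omega$ and $R\ge3$,
\begin{equation}\label{eq:two}
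ce^{2dR}\le\Vol B(x,R)\le Ce^{2dR}.
\end{equation}
The upper bound is Proposition~\ref{prop:mean}. For the lower bound, let $\rho=\tanh K_\Omega(x,\cdot)$ and $R\ge1$, and consider $u=e^{2R}\max\{\log(\rho/\tanh R),0\}$. This function is plurisubharmonic and uniformly bounded. Outside $B(x,R)$ it differs from $e^{2R}\log\rho$ by a constant. So by Stokes' theorem, $(dd^cu)^d$ has mass $\gtrsim e^{2dR}$ on $B(x,R+1)$. By the Chern--Levine--Nirenberg inequality and bounded geometry, it has bounded mass on each unit ball. So at least $ce^{2dR}$ unit balls are needed to cover $B(x,R+1)$, and~\eqref{eq:two} follows.

Let $\mathcal F$ be a Borel fundamental domain for $\Gamma$. Let $E=\Gamma\cdot B(o,s)$, with $s$ so large that $C\Vol(\mathcal F\setminus E)\le\frac c2\Vol(\mathcal F\cap E)$. By unfolding and~\eqref{eq:two},
\[
\int_{\mathcal F\cap E}\Vol(B(x,R)\setminus E)\,d\Vol(x)=\int_{\mathcal F\setminus E}\Vol(B(y,R)\cap E)\,d\Vol(y)\le\frac c2e^{2dR}\Vol(\mathcal F\cap E).
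\]
So some $x\in E$ has $\Vol(B(x,R)\cap E)\ge\frac c2e^{2dR}$, and by invariance we may take $x\in B(o,s)$. Hence $B(o,R+2s)$ contains $\gtrsim e^{2dR}$ points of $\Gamma\cdot o$.
\end{proof}

\appendix

\section{Simple Lie groups of Hermitian type}

The following facts are standard; see~\cite[Chapters VI, VIII, IX]{H2001} and~\cite{W1972}.

Let $S$ be a connected Lie group, possibly with infinite center, whose Lie algebra $\sL=\lL\oplus\pL$ is simple and non-compact. Let $L$ be the connected subgroup with Lie algebra $\lL$. It contains the center of $S$ and is its own normalizer. The algebra $\sL$ is of \emph{Hermitian type} exactly when it has a non-zero $\Ad(L)$-fixed vector $Z$. In that case $Z$ spans the center of $\lL$, and it can be scaled so that $(\ad Z)^2=-1$ on $\pL$. Then:

\begin{enumerate}
\item The element $e^{2\pi Z}$ is central in $S$, and $L=L_0\,e^{2\pi\mathbb ZZ}$ for some compact set $L_0\subset L$.
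\item With the complex structure defined by $\ad Z$, the space $D=S/L$ is a bounded symmetric domain. We write $m$ for its dimension. In the Harish-Chandra realization $D$ is convex, the base point $x_0$ is the origin, and $e^{tZ}$ acts as multiplication by $e^{it}$.
\item If $r$ is the real rank, then $\sL$ contains $r$ commuting copies of $\mathfrak{sl}_2(\Rb)$. Their orbit through $x_0$ is a polydisk, embedded isometrically for the Kobayashi distance, whose $L$-translates cover $D$. The $j$-th copy contains a nilpotent element $Y_j$ which spans a restricted root space. Each line $\Rb Y_j$ is conjugate under $L$ to the highest restricted root space.
\end{enumerate}

In ${\rm SL}_2(\Rb)$, every element is a product of a rotation, an upper triangular unipotent matrix and another rotation. So (1) and (3) show that each $s\in S$ can be written as
\[
s=l\,e^{x_1Y_1+\dots+x_rY_r}\,l',\qquad l\in L_0,\quad l'\in L,\quad x_j\in\Rb,
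\]
and that
\begin{equation}\label{eq:norm}
\|\Ad(s^{\pm1})\|\asymp\big(1+\max|x_j|\big)^2\asymp e^{2K_D(x_0,sx_0)}.
\end{equation}

\end{document}
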